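\documentclass[leqno,10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[totalheight=24cm,totalwidth=17cm]{geometry}
\newtheorem{thmintro}{Theorem}
\newtheorem{conjintro}[thmintro]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{parag}[thm]{}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\Gm{\mathbb G_m}\def\cC{\mathcal C}\def\cO{\mathcal O}
\def\sg{\sigma}\def\eps{\varepsilon}\def\ol{\overline}
\def\bB{\mathbf B}\def\bD{\mathbf D}\def\bH{\mathbf H}\def\bK{\mathbf K}
\def\bM{\mathbf M}\def\bN{\mathbf N}\def\bL{\mathbf\Lambda}\def\bDe{\mathbf\Delta}
\def\GL{\operatorname{GL}}\def\Cl{\operatorname{Cl}}\def\dv{\operatorname{div}}
\def\ord{\operatorname{ord}}\def\im{\operatorname{Im}}
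\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\ }

\title{On the Grothendieck conjecture on $p$-curvatures for nonlinear\\
$q$-difference and elliptic difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of the Grothendieck conjecture on $p$-curvatures for nonlinear $q$-difference systems of any order, over any finitely generated field of characteristic zero: the general solution of $y(qx)=R(x,y(x))$ is rational if and only if almost all the curvatures of the system are trivial. We prove the same criterion for difference equations on an elliptic curve, when the step varies with a parameter. In this second setting the linear case is new as well.

We deduce the nonlinear form of Katz's conjecture for these equations: the transversal part of the Galois pseudogroup of Malgrange is the smallest pseudogroup that contains almost all the curvatures.
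\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In this paper we show that the curvature criterion of Di Vizio and Hardouin for the rationality of the solutions of a $q$-difference equation does not depend on the equation being linear. When $q$ is a parameter, it does not depend on the multiplicative group either: it also holds on elliptic curves.

\medskip
Grothendieck conjectured that a linear differential equation over $\Q(x)$ has only algebraic solutions if its $p$-curvatures vanish for almost all $p$. Katz \cite{Kat} showed that this amounts to a description of the Lie algebra of its Galois group by the $p$-curvatures. The nonlinear form of the question is the following (see \cite{Bos}).

\begin{conjintro}[Ekedahl, Shepherd-Barron, Taylor; Bost]\label{conj}
If an algebraic foliation over a number field is closed under $p$-th powers modulo almost all primes $p$, then its leaves are algebraic.
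\end{conjintro}

Both conjectures are open; see \cite{Bos,LL} for some known cases. For \emph{linear} $q$-difference equations, following a question of B\'ezivin \cite{Bez}, a curvature criterion was proved by Di Vizio over number fields \cite{DV}, and by Di Vizio and Hardouin over finitely generated fields \cite{DVH,DVH2}. They used it to compare the linear Galois theory with the nonlinear theory of Malgrange and Granier \cite{Gra}, and suggested that it should lead to an arithmetic approach to integrability in the sense of \cite{CR}. In \cite[Introduction]{DVH2} they also ask whether the criterion holds for other algebraic groups, and recall that it fails for the additive group \cite[\S5.4]{vdPS}.

\medskip
Our main result is the $q$-analogue of Conjecture \ref{conj}. Let $C$ be a finitely generated extension of $\Q$, and let $q\in C^*$ not be a root of unity. Consider a system
\begin{equation}\tag{$\mathcal S$}\label{eq:S}
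y(qx)=R(x,y(x)),\qquad R\in C(x,y_1,\dots,y_n)^n,\quad\det(\partial R/\partial y)\neq0,
\end{equation}
and the rational map $f(x,y)=(qx,R(x,y))$. A \emph{rational general solution} is a solution $y(x,c)$ in $C(x,c_1,\dots,c_n)^n$ such that $c\mapsto y(x,c)$ is birational. If $q$ has finite order $\kappa_v$ modulo a place $v$, the \emph{curvature} at $v$ is the reduction of $f^{\kappa_v}$ modulo $\phi_v=q^{\kappa_v}-1$, locally at $v$.

\begin{thmintro}[cf.\ Corollary \ref{cor:general} below]\label{thmintro:q}
The system \eqref{eq:S} has a rational general solution if and only if almost all its curvatures are the identity.
\end{thmintro}

For $C=\Q(q)$, with $q$ transcendental, the condition says that $f^m$ becomes the identity when $q$ is specialized to a root of unity of order $m$, for almost all $m$. For $C=\Q$ it is a congruence modulo the power of $p$ that divides $q^{\kappa_p}-1$, for almost all primes $p$. These are the same conditions as in \cite{DV,DVH}. Nothing is assumed about fixed points of $f$, about formal solutions, or about the degrees of the iterates of $f$.

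Now replace $x\mapsto qx$ by the translation by a point $q$ of infinite order on an elliptic curve. Suppose that the curve and the point are defined over a function field in one variable over $\Q$, and that $q$ has infinitely many torsion specializations. Each of them gives a curvature.

\begin{thmintro}[cf.\ Theorem \ref{thm:elliptic} and Corollary \ref{cor:general} below]\label{thmintro:ell}
An elliptic difference system of this kind, linear or not, has a rational general solution if and only if almost all its curvatures are the identity.
\end{thmintro}

Since these theorems hold in every dimension, they can be applied to the frame bundles of the phase space. This gives a statement about arbitrary systems, whose curvatures need not be trivial.

\begin{thmintro}[cf.\ Theorem \ref{thm:katz} and Corollary \ref{cor:malgrange} below]\label{thmintro:katz}
In both settings, the rational differential invariants of almost all the curvatures form the field generated by $x$ and by the rational differential invariants of $f$. Hence the transversal Galois pseudogroup of the system is the smallest pseudogroup that contains almost all the curvatures.
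\end{thmintro}

The proofs in \cite{DV,DVH} expand a fundamental solution at the fixed point $x=0$ and apply a Borel--Dwork criterion. A nonlinear system comes with no such expansion, and a translation of an elliptic curve has no fixed point. We treat the two difficulties separately.

In \S\ref{sec:elliptic} we solve a linear elliptic system on an annulus, by a Newton scheme in which the triviality of the curvatures cancels the small divisors. Levi's extension theorem then spreads the solution over the curve. The use of a complex parameter against small divisors is familiar from the work of Ilyashenko and P\'erez-Marco \cite{PM}.

In \S\ref{sec:reduction} we show that a map of a uniruled variety which has finite order modulo infinitely many places is a projective linear system over a variety of smaller dimension. The tools are Xie's semicontinuity of dynamical degrees \cite{Xie} and Birkar's theorems on Fano fibrations \cite{Bir1,Bir2}, which we put in a convenient form in \S\ref{sec:bounded}. For surfaces, the model for this kind of statement is the classification of Gizatullin and Diller--Favre \cite{DF}. In \S\ref{sec:main} we conclude by induction on the dimension. The linear theorem of \cite{DV,DVH} is an input to this induction.

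\medskip
The following questions are not settled here.
\begin{trivlist}
\item\emph{Reduction modulo $p$.} B\'ezivin's original conjecture asks for a congruence modulo $p$ rather than modulo $\phi_v$. We do not prove it. Our argument needs the full modulus $\phi_v$ only when it invokes the linear theorem, so it reduces the nonlinear version of that conjecture to the linear one over finitely generated fields.
\item\emph{Other base fields.} The argument of \S\ref{sec:elliptic} needs a parameter, and says nothing about elliptic curves and points defined over a number field. All our fields have characteristic zero.
\item\emph{Differential equations.} Our results do not imply Conjecture \ref{conj}, or its linear case.
\end{trivlist}

\section{Notation and definitions}\label{sec:not}

\begin{parag}{\bfseries The base field.}
We fix a field $K$, an algebraic group $G$ over $K$, written multiplicatively, and a point $q\in G(K)$ of infinite order, in one of the following cases:
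\begin{itemize}
\item[(I)] $G=\Gm$ and $K$ is a number field;
\item[(II)] $G=\Gm$, $q$ is transcendental, and $K$ is a finite extension of $\Q(q)$;
\item[(III)] $G$ is an elliptic curve, and $K$ is finitely generated of transcendence degree one over $\Q$.
\end{itemize}
Let $S$ be $\operatorname{Spec}\cO_K$ in case (I), and a smooth curve over $\Q$ with function field $K$ otherwise. We remove finitely many points from $S$ whenever it is convenient. Let $\cC$ be the set of closed points $v\in S$ at which the reduction of $q$ has finite order $\kappa_v$. We set $\phi_v=q^{\kappa_v}-1$ in cases (I) and (II). In case (III), $\phi_v$ is a uniformizer at $v$, and \emph{we assume that $\cC$ is infinite}. By Manin's theorem of the kernel, this only excludes the pairs $(G,q)$ that can be defined over $\ol\Q$.
\end{parag}

\begin{parag}{\bfseries Local coordinates in case (III).}\label{par:local}
Let $t_0\in S(\C)$ be a point at which $q$ has finite order $\kappa$. Near $t_0$ write $G_t=\C/(\Z+\Z\omega(t))$, and let $p(t)$ be a holomorphic logarithm of $q$. Then
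$$
\kappa p=\tau+m_1+m_2\omega,\qquad m_1,m_2\in\Z,\quad\tau(t_0)=0,\quad\tau\not\equiv0.
$$
Replacing $t_0$, if necessary, by a nearby point where $\tau=1/n$, we may assume that $\tau$ is a local coordinate. Write $p=b_1+b_2\omega$ with $b_1,b_2$ real. At $t_0$ we have $d\tau=\kappa(db_1+\omega\,db_2)$. Hence $(b_1,b_2)$ is a real analytic system of coordinates near $t_0$, and $q^n=1$ exactly at the points of $\frac1n\Z^2$.
\end{parag}

\begin{lemma}\label{lem:coprime}
For every $m\geq1$ there are infinitely many $v\in\cC$ with $\kappa_v$ prime to $m$.
\end{lemma}

\begin{proof}
This is clear in case (II), and follows from \S\ref{par:local} in case (III). In case (I), let $T$ be a finite set of places outside which $q$ and $q-1$ are units. The $T$-unit equation has finitely many solutions. So for every large prime $\ell$ some $v\notin T$ divides $q^\ell-1$, and then $\kappa_v=\ell$.
\end{proof}

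\begin{parag}{\bfseries Difference fields and their curvatures.}
By a \emph{difference field} we mean a finitely generated extension $F$ of $K$, in which $K$ is algebraically closed, with a $K$-endomorphism $\sg$. Thus $F=K(X)$ and $\sg=f^*$, for a dominant rational self-map $f$ of a geometrically integral variety $X$. Additional transcendental constants are regarded as elements of the fixed field $F^\sg$.

Spread $X$ out over $S$. Almost all fibres are geometrically integral, and the fibre at $v$ defines a valuation ring $\cO_{F,v}\subset F$, unramified over $\cO_{K,v}$, with residue field $F_v$. Up to finitely many $v$, these rings do not depend on the model and are compatible with any given embedding of fields. In particular $\sg$ acts on $\cO_{F,v}$, and induces an endomorphism $\sg_v$ of $F_v$, for almost all $v$.

For $v\in\cC$, the \emph{curvature} is the endomorphism of $\cO_{F,v}/(\phi_v)$ induced by $\sg^{\kappa_v}$. We say that $F$ has \emph{zero curvature} if it is the identity for almost all $v\in\cC$. In general we set
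$$
F^\psi=\{h\in F:\ \sg^{\kappa_v}h\equiv h\bmod\phi_v\cO_{F,v}\text{ for almost all }v\in\cC\}.
$$
This is a difference subfield of $F$ containing $F^\sg$. If $h_1,\dots,h_m$ generate $F$ over $K$, then $\cO_{F,v}$ is a localization of $\cO_{K,v}[h_1,\dots,h_m]$ for almost all $v$. Therefore $F$ has zero curvature if and only if $F=F^\psi$, and $F^\psi$ always has zero curvature.
\end{parag}

\begin{parag}{\bfseries Split fields.}\label{par:split}
We write $F(t)$ for the function field of $G_F$, where $t$ is the generic point, and extend $\sg$ by $\sg t=qt$. We say that $F$ is \emph{split} if $F(t)=F(t)^\sg(t)$.

We use two standard facts of difference algebra. First, $F(t)^\sg$ and $K(t)$ are linearly disjoint over $K$. Second, fixed fields of automorphisms, and solution spaces of linear systems, are compatible with extensions of the constants. In particular, having zero curvature and being split are both unaffected by a finite extension of $K$.

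Suppose that $F$ is split and that there is a point $x\in G(F)$ with $\sg x=qx$. Then
\begin{equation}\label{eq:split}
F=F^\sg(x).
\end{equation}
Indeed $u=tx^{-1}$ is generic over $F$ and fixed by $\sg$. So $F(t)^\sg=F^\sg(u)$, and $F(u)=F(t)=F^\sg(x)(u)$.
\end{parag}

\begin{parag}{\bfseries Linear systems.}
Let $C$ be a difference field on which $\sg$ is the identity, and let $A\in\GL_N(C(t))$. We set $A_n=\sg^{n-1}(A)\cdots\sg(A)A$. The system $\sg Y=AY$ has zero curvature if $A_{\kappa_v}\equiv1$ modulo $\phi_v$ for almost all $v\in\cC$.
\end{parag}

\begin{thm}[{\cite[Theorem 7.1.1]{DV}, \cite[Theorem 5.4]{DVH}, \cite{DVH2}}]\label{thm:DVH}
In cases {\rm(I)} and {\rm(II)}, a linear system with zero curvature has a solution in $\GL_N(C(t))$.
\end{thm}

\section{Linear elliptic difference equations}\label{sec:elliptic}

In this section we prove:

\begin{thm}\label{thm:elliptic}
In case {\rm(III)}, a linear system with zero curvature has a solution in $\GL_N(C(t))$.
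\end{thm}

\subsection{Solution on an annulus}

We write $e(z)=e^{2\pi iz}$ and use an operator norm on matrices.

\begin{prop}\label{prop:KAM}
Let $A(\tau,z)$ be an invertible matrix, holomorphic near $\{0\}\times\R/\Z$ in $\C\times\C/\Z$. Suppose that, for $\tau$ small,
\begin{equation}\label{eq:closing}
A(\tau,z+(n-1)\tau)\cdots A(\tau,z+\tau)A(\tau,z)=1\quad\text{whenever }n\geq1\text{ and }n\tau\in\Z.
\end{equation}
Then there is an invertible matrix $Y$, holomorphic near $\{0\}\times\R/\Z$, with $Y(\tau,z+\tau)=A(\tau,z)Y(\tau,z)$.
\end{prop}

\begin{proof}
Fix $0<\rho\leq1$ such that $A$ is holomorphic near $\{0\}\times\{|\im z|\leq\rho\}$. Condition \eqref{eq:closing} is preserved by the gauge transformations $A\mapsto Y(\tau,z+\tau)^{-1}AY$.

\step{Step 1. For any given $m$, we may assume that $A=1+O(\tau^m)$, with the same $\rho$.}
By \eqref{eq:closing} for $\tau=0$ we have $A=1+\tau B(z)+O(\tau^2)$. For $\tau=1/n$, the product \eqref{eq:closing} is an Euler scheme for $Y'=BY$ along $[z,z+1]$. Hence a fundamental solution of this equation is $1$-periodic. Used as a gauge, it gives $m=2$. If $A=1+\tau^mB(z)+O(\tau^{m+1})$ with $m\geq2$, the same product equals $1+n^{1-m}\int_0^1B+O(n^{-m})$. So $B$ has a periodic primitive $\beta$, and the gauge $1+\tau^{m-1}\beta$ increases $m$ by one.

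\step{Step 2. One step of the iteration.}
Let $0<\theta\leq1$. For $0<r\leq\rho$ set
$$
D_r=\{|\tau|\leq\theta r\},\qquad\Omega_r=\{(\tau,z):\tau\in D_r,\ |\im z|\leq r,\ |\im(z+\tau)|\leq r\}.
$$
Suppose that $A=1+a$, that $\|a\|\leq1$ on $\Omega_r$, and that $\|a\|\leq\eps<1$ on the part of $\Omega_r$ where $\tau$ is real. Let $0<\delta<r/4$. Below, $0<c\leq1/10$ and $c_1$ are absolute constants, and $\ll$ denotes an inequality up to a factor $c_1(\theta\delta)^{-c_1}$.

Expand $a=\sum_ka_k(\tau)e(kz)$, and put $w_k(\tau)=\max(1,|e(k\tau)|)$. Cauchy's estimate gives $\|a_k\|\leq e^{-2\pi|k|r}w_k$ on $D_r$, with an extra factor $\eps$ on the real diameter. Since $\log w_k$ is harmonic on the upper and lower half-discs, the two-constants theorem gives
\begin{equation}\label{eq:two}
\|a_k(\tau)\|\leq\eps^{\gamma}e^{-2\pi|k|r}w_k(\tau)\qquad(\tau\in D_{r-\delta}),
\end{equation}
with $\gamma=c\delta$ in general, and with $\gamma=9/10$ if $|\im\tau|\leq c\theta\delta$.

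If $n\tau\in\Z$ and $n\eps\leq1$, expanding \eqref{eq:closing} gives $\|\sum_{j<n}a(\tau,z+j\tau)\|\leq(n\eps)^2$. Taking Fourier coefficients, we get
\begin{equation}\label{eq:res}
\|a_k(\tau)\|\leq n\eps^2e^{-2\pi|k|r}\qquad(\tau\in D_r,\ n\tau\in\Z,\ k\in n\Z).
\end{equation}
This also holds, trivially, if $n\eps>1$. On the real diameter of $D_{r-2\delta}$ we have $\|a_0'\|\ll\eps^{9/10}$, by \eqref{eq:two}. Using \eqref{eq:res} with $n=\lceil\eps^{-1/2}\rceil$, we find that $\|a_0\|\ll\eps^{7/5}$ on this diameter.

For $k\neq0$ define
$$
b_k(\tau)=\sum_{m\in\Z,\ m/k\in D_r}a_k(m/k)\,\frac{e(k\tau)-1}{2\pi i(k\tau-m)},\qquad
g_k(\tau)=\frac{a_k(\tau)-b_k(\tau)}{e(k\tau)-1}.
$$
The function $b_k$ interpolates $a_k$ at the zeros of $e(k\tau)-1$, so $g_k$ is holomorphic. Each fraction in $b_k$ is bounded by $w_k$, hence $\|b_k\|\leq3k^2\eps^2e^{-2\pi|k|r}w_k$ by \eqref{eq:res}. Moreover $|e(k\tau)-1|/w_k$ is at least a constant multiple of $\min(1,\operatorname{dist}(k\tau,\Z))$. Let $s=c\theta\delta$ and $\tau\in D_{r-2\delta}$. The distance from $k\tau'$ to $\Z$ is at least $s/8$, either for $\tau'=\tau$ or on the whole circle $|\tau'-\tau|=s/(4|k|)$. The maximum principle therefore gives
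$$
\|g_k(\tau)\|\ll k^2\eps^\gamma e^{-2\pi|k|r},
$$
with $\gamma=c\delta$ in general and $\gamma=9/10$ for real $\tau$. So $g=\sum_{k\neq0}g_ke(kz)$ satisfies $\|g\|\ll\eps^\gamma$ for $\tau\in D_{r-2\delta}$ and $|\im z|\leq r-2\delta$. Summing \eqref{eq:two}, we also have $\|a\|\ll\eps^{c\delta}$ on $\Omega_{r-2\delta}$.

Assume that $\|g\|\leq1/4$. The gauge $1+g$ replaces $a$ by
$$
\tilde a=(1+g(\tau,z+\tau))^{-1}\bigl(a+g-g(\tau,z+\tau)+ag\bigr).
$$
The last factor equals $a_0+\sum_{k\neq0}b_ke(kz)+ag$. On $\Omega_{r-2\delta}$ we obtain
\begin{equation}\label{eq:step}
\|\tilde a\|\ll\eps^{c\delta},\qquad\text{and}\qquad\|\tilde a\|\ll\eps^{7/5}\ \text{ for real }\tau.
\end{equation}

\step{Step 3. Convergence.}
For $j\geq1$ let $\delta_j=\rho/(10j^2)$, so that $\sum2\delta_j<\rho/2$. Choose an integer $m$ such that $m(5/4)^{j-1}c\delta_j\geq c_1+j$ for all $j$, and set $\eps_j=\theta^{m(5/4)^{j-1}}$. By Step 1 we may assume that $A=1+O(\tau^{m+1})$. For $\theta$ small we then have $\|a\|\leq\eps_1$ on $\Omega_\rho$, and
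$$
c_1(\theta\delta_j)^{-c_1}\eps_j^{c\delta_j}\leq c_1\delta_j^{-c_1}\theta^j\leq4^{-j}\qquad\text{for all }j.
$$
We can therefore apply Step 2 successively with $(\eps,\delta)=(\eps_j,\delta_j)$. The $j$-th gauge is within $4^{-j}$ of the identity. By \eqref{eq:step}, the new error is at most $4^{-j}$, and at most $\eps_{j+1}$ for real $\tau$. The product of the gauges converges to the required $Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:elliptic}}

Let $T\to S$ be a smooth model of $C$ with geometrically integral fibres. After shrinking, the polar divisors of $A^{\pm1}$ contain no fibre of $G_T\to T$, and $A_{\kappa_v}=1$ above every $v\in\cC$. Choose $t_0,\kappa,\tau$ as in \S\ref{par:local}. Choose a holomorphic section of $T(\C)\to S(\C)$ near $t_0$ which lies in no proper $\Q$-subvariety of $T$. Along it, $A$ becomes a meromorphic matrix $A(\tau,z)$, with periods $1$ and $\omega(\tau)$ in $z$, and $\sg$ becomes $z\mapsto z+p(\tau)$.

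Choose a horizontal circle in $\C/\Z$ on which the factors of $A_\kappa$ and their inverses have no pole at $\tau=0$. If $n\tau\in\Z$, then $q^{n\kappa}=1$ and so $A_{n\kappa}=1$. Thus Proposition \ref{prop:KAM} applies to $A_\kappa$ near this circle. We obtain a disc $D$ about $0$, an annulus $U\subset\C/\Z$, and an invertible holomorphic matrix $Y$ on $D\times U$ with
\begin{equation}\label{eq:Y}
Y(\tau,z+\tau)=A_\kappa(\tau,z)Y(\tau,z).
\end{equation}

Take $D$ small compared with the width of $U$, and let $D^+=D\cap\{\im\tau>0\}$. Equation \eqref{eq:Y} extends $Y$ meromorphically to $D^+\times\C/\Z$. The envelope of holomorphy of
$$
(D\times U)\cup(D^+\times\C/\Z)
$$
is $D\times\C/\Z$. Indeed, if $\sum h_k(\tau)e(kz)$ is holomorphic on this union, the subharmonic functions $|k|^{-1}\log|h_k|$ are locally uniformly bounded above on $D$. They tend to $-\infty$ locally uniformly on $D^+$, hence on $D$. By Levi's theorem, a meromorphic function on a domain of $\C^2$ extends to its envelope of holomorphy \cite{KS}. So $Y$ is meromorphic on $D\times\C/\Z$.

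By \eqref{eq:Y}, the matrices
$$
P_1=Y(\tau,z)^{-1}Y(\tau,z+\omega),\qquad P_2=Y(\tau,z+p)^{-1}A(\tau,z)Y(\tau,z)
$$
have periods $1$ and $\tau$ in $z$. Their $z$-derivatives thus vanish for uncountably many real $\tau$, hence identically. So $P_1$ and $P_2$ are meromorphic functions of $\tau$ alone.

At the points where $n\tau\in\omega(\tau)+\Z$ we have $A_{n\kappa}=1$. Outside a discrete set, \eqref{eq:Y} then gives $P_1=1$. As $n$ varies, these points accumulate at every real point of $D$. Therefore $P_1\equiv1$, and $Y$ is elliptic in $z$.

Next, $A_n=Y(\tau,z+np)P_2^nY(\tau,z)^{-1}$ for all $n$. For $n=\kappa$ this gives $P_2^\kappa\equiv1$. It also gives $P_2^\ell=1$ at the points where $q^\ell=1$, outside a discrete set. These points are dense near $0$ when $\ell$ runs over the primes not dividing $\kappa$. Therefore $P_2\equiv1$.

We have shown that $Y(\tau,\cdot)$ is a fundamental solution of the system, with elliptic entries, for all but countably many $\tau$. We may choose such a $\tau$ for which the corresponding point of $T(\C)$ defines an embedding $C\hookrightarrow\C$. Solution spaces are compatible with this extension of the constants, and the theorem follows.\qed

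\section{Boundedness of almost Calabi--Yau pairs}\label{sec:bounded}

In this section the ground field is algebraically closed of characteristic zero, and divisors have rational coefficients.

\begin{parag}{\bfseries b-divisors.}
The \emph{models} of a function field are normal and projective. A \emph{divisor of the field} is a prime divisor on some model, identified with its valuation. A \emph{b-divisor} $\bD$ assigns a coefficient $\bD(E)$ to each of them, and has a trace $\bD_W$ on each model $W$. We write $\bK$ for the b-divisor of a rational form of top degree. A $\Q$-Cartier divisor $D$ on a model defines, by pull-back, a b-divisor $\ol D$, which is called nef, big or semiample if $D$ is.

Let $W$ be $\Q$-factorial, let $B\geq0$ be a divisor on $W$, and let $\bM$ be nef. The \emph{log discrepancy} of $E$ is
$$
a(E;W,B,\bM)=1+(\bK+\bM)(E)-\ol{K_W+B+\bM_W}(E).
$$
The triple $(W,B,\bM)$ is \emph{$\eps$-lc} if all these numbers are at least $\eps$. They do not decrease if we decrease $B$ or remove a nef summand from $\bM$.

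Suppose that $\bM$ is semiample and that the triple is $\eps$-lc, with $\eps\leq1/2$. By Bertini's theorem on a log resolution, there is an effective $\ol R\sim_\Q\bM$ such that the ordinary pair $(W,B+R_W)$ is $\eps$-lc. Its log discrepancies are $a(E;W,B,\bM)-\ol R(E)$. We call $R$ a \emph{general member} of $\bM$.
\end{parag}

\begin{parag}{\bfseries The results that we use.}
\begin{itemize}
\item[(A)] \cite{BCHM} Let $(Y,B)$ be log smooth and klt, let $M$ be big and semiample, and let $Y\to Z$ be a projective morphism. One can run a $(K_Y+B+M)$-minimal model program over $Z$, and log discrepancies do not decrease along it. If $K_Y+B+M$ is pseudo-effective over $Z$, it ends with a $\Q$-factorial model on which this divisor is semiample over $Z$. Otherwise it ends with a Mori fibre space.

\item[(B)] \cite[Theorems 1.2--1.4]{Bir1} Given $d,r,\eps$, there are $r',u>0$ with the following property. Let $(W,\Gamma)$ be a $\Q$-factorial $\eps$-lc pair of dimension $d$, and let $h:W\to Z$ be a contraction such that $-K_W$ is big over $Z$ and $K_W+\Gamma\sim_\Q h^*\Lambda$. Let $H_Z$ be very ample, with $H_Z^{\dim Z}\leq r$ and $H_Z-\Lambda$ ample. Then $(W,(1+u)\Gamma)$ is klt, and $W$ has a very ample divisor $H$ with $H^d\leq r'$ and $h^*H_Z\cdot H^{d-1}\leq r'$. (For the last bound, apply Theorem 1.3 of \cite{Bir1} after adding half of a general member of $|h^*H_Z|$ to $\Gamma$.)

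\item[(C)] Let $(W,B,\bM)$ be $\eps$-lc of dimension $d$, with $\bM$ semiample. Let $g:W\to Z$ be a contraction such that $-K_W$ is big over $Z$ and $K_W+B+\bM_W=g^*\Lambda$. For a divisor $P$ of the function field of $Z$, write $E\to P$ if $\ord_E$ restricts to $m_E\ord_P$ with $m_E>0$, and set
$$
\ell(P)=\inf_{E\to P}a(E;W,B,\bM)/m_E.
$$
Then the moduli b-divisor $\ol\Lambda-\bK_Z-(1-\ell)$ is the pull-back of a nef divisor on some model \cite[Theorem 1.4]{Fil}. Here $\bK_Z$ is the canonical b-divisor of the base. Moreover $\ell(P)\geq\delta$ for a rational $\delta=\delta(d,\eps)\in(0,1/2]$, by \cite[Theorem 1.1]{Bir2} applied to a general member of $\bM$.
\end{itemize}
\end{parag}

The next standard lemma allows us to check the ampleness hypothesis of (B) on degrees.

\begin{lemma}\label{lem:degree}
Given $d$ and $r$, there is an integer $c$ with the following property. Let $W$ be normal and projective of dimension $d$, let $H$ be very ample, and let $D\geq0$ be $\Q$-Cartier. If $H^d\leq r$ and $D\cdot H^{d-1}\leq r$, then $cH-D$ is ample.
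\end{lemma}

\begin{proof}
A prime divisor of degree $e$ lies in a hypersurface of degree $e$ which does not contain $W$. So $rH-D$ is $\Q$-linearly equivalent to an effective divisor. The pairs $(W,H)$ belong to finitely many families, which after stratification have simultaneous resolutions $\nu:\tilde W\to W$, with very ample divisors $\tilde H$. Thus the $\tilde H$-degree $e$ of $\nu^*D$ is bounded. On the smooth variety $\tilde W$, cones over the components of $\nu^*D$ show that $e\tilde H-\nu^*D$ is nef.

It remains to see that every curve in $W$ is the image of a curve $\Gamma\subset\tilde W$ with $\tilde H\cdot\Gamma\leq c'\,\nu^*H\cdot\Gamma$, for a uniform $c'$. This follows by noetherian induction on the total space of a family. Above an irreducible closed subset choose a generically finite multisection. On it, $c'\nu^*H-\tilde H$ is effective relative to the parameter space for large $c'$. This settles the curves outside a smaller closed subset.
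\end{proof}

\begin{defn}
A \emph{test class} on a smooth projective variety $Y$ is a linear form $\alpha$ on $\operatorname{Pic}(Y)_\Q$ which is nonnegative on effective divisors and satisfies
$$
\alpha\bigl(\dv(dh_1\wedge\dots\wedge dh_j)\bigr)\leq-1
$$
for all $j\geq1$ and all algebraically independent rational functions $h_1,\dots,h_j$.
\end{defn}

The following proposition is an approximate version of the boundedness of rationally connected Calabi--Yau pairs. Its proof follows the induction along Fano fibrations of \cite{BDS,Bir2}, with a boundary on the base in the manner of \cite{FM}.

\begin{prop}\label{prop:bounded}
Given $d$ and a rational $\eps\in(0,1/2]$, there are $\eta>0$, $\eps'\in(0,1/2]$ and $r$ with the following property. Let $(Y,B)$ be projective and log smooth of dimension $d$, with the coefficients of $B$ in $[0,1-\eps]$. Let $M$ be nef on $Y$, and let $\alpha$ be a test class. Suppose that
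$$
K_Y+B+M\text{ is pseudo-effective}\qquad\text{and}\qquad\alpha(K_Y+B+M)<\eta.
$$
Set $\bM=\ol M$, and let $\bB$ be the b-divisor equal to $B$ on $Y$ and to $1-\eps$ on the divisors exceptional over $Y$. Then there are a $\Q$-factorial model $W$ and a very ample $H$ on $W$ such that $(W,\bB_W,\bM)$ is $\eps'$-lc, $H^d\leq r$, and $(K_W+\bB_W+\bM_W)\cdot H^{d-1}\leq r$.
\end{prop}

\begin{proof}
We argue by induction on $d$, with nothing to prove for $d=0$. We take $\eta\leq1/2$, and impose further conditions on it as we go. Adding a small ample divisor, we may assume that $M$ is ample.

\step{Step 1. The threshold fibration.}
Let $s\leq1$ be the least number such that $D=K_Y+s(B+M)$ is pseudo-effective. Since $\alpha(K_Y)\leq-1$, we have $0\leq\alpha(D)<-(1-s)+\eta$. So $s>1-\eta$ and $\alpha(D)<\eta$. The number $s$ is rational \cite[Corollary 1.1.5]{BCHM}, and $D$ is not big. By (A), after changing $M$ in its $\Q$-linear class, $D$ is effective.

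Put $\bD=\bK+s(\bB+\bM)$. The log discrepancies of the log smooth pair $(Y,sB)$ are at least $1-s(1-\eps)$, so $\bD\geq\ol D\geq0$. For the same reason $\bD\geq\ol{\bD_{\tilde Y}}$ for every log resolution $\tilde Y$ of $(Y,B)$.

Let $\mathcal Z$ be the function field of the Iitaka fibration of $D$. It has transcendence degree less than $d$. For a divisor $P$ of $\mathcal Z$ set
$$
\bL(P)=\inf_{E\to P}\frac{\bD(E)}{m_E},\qquad\mu(P)=\inf_{E\to P}\frac{1+(\bK+s\bM)(E)}{m_E}.
$$
Define $\bDe=\bL+1-\mu$ and $\bN=\mu-1-\bK_{\mathcal Z}$. Then $\bL=\bK_{\mathcal Z}+\bDe+\bN\geq0$.

\step{Step 2. Relative minimal models.}
Let $Z'$ be any model of $\mathcal Z$, and let $\tilde Y$ be a log resolution of $(Y,B)$ which maps to $Z'$. Applying (A) to $\bD_{\tilde Y}$ over $Z'$, we get contractions
\begin{equation}\label{eq:relative}
W\xrightarrow{\ g\ }Z''\xrightarrow{\ \nu\ }Z',\qquad\bD_W\sim_\Q g^*\Lambda'',
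\end{equation}
where $\Lambda''$ is ample over $Z'$ and $(W,s\bB_W,s\bM)$ is $\eps$-lc. The map $\nu$ is birational, because $\bD_{\tilde Y}$ has Iitaka dimension zero on the generic fibre of its Iitaka fibration. The divisor $-K_W$ is big over $Z'$, because $\bM_W$ is big.

As $\bD_W$ is effective, we may choose $\Lambda''$ so that $\bD_W=g^*\Lambda''$. We have $\bD\geq\ol{\bD_W}$, with equality on the divisors of $W$. It follows that $\Lambda''=\bL_{Z''}$. In the notation of (C), $\ell=\mu-\ol{\Lambda''}$. Hence the moduli b-divisor is $\bN$, which is therefore nef. Also $\bDe(P)=1-\ell(P)$ for $P$ on $Z''$, and $\ell(P)\leq1$ since $P$ is dominated by a divisor of $W$. Every $P$ lies on some $Z'$, so
$$
0\leq\bDe\leq1-\delta,\qquad\delta=\delta(d,\eps).
$$

\step{Step 3. Induction on the base.}
Choose a smooth model $Z_1$ of $\mathcal Z$ on which $\bN$ descends, which contains every $P$ such that $E\to P$ for a divisor $E$ of $Y$, and on which $\bDe_{Z_1}$ has simple normal crossings. The second condition only requires extracting finitely many divisors, and the third is obtained by a further log resolution.

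Let $\pi:\tilde Y\to Y$ be a resolution with a morphism $g_1:\tilde Y\to Z_1$, and set $\alpha_1=\alpha\circ\pi_*\circ g_1^*$. For a rational form $\varpi$ on $Z_1$ we have $g_1^*\dv\varpi\leq\dv g_1^*\varpi$. So $\alpha_1$ is a test class. By the choice of $Z_1$ and the definition of $\bL$, we have $\pi_*g_1^*\bL_{Z_1}\leq D$. So $\alpha_1(\bL_{Z_1})<\eta$.

For $\eta$ small, the induction hypothesis applies to $(Z_1,\bDe_{Z_1})$ and $\bN_{Z_1}$, with $\delta$ in place of $\eps$. The b-divisor which plays the role of $\bB$ is at least $\bDe$. We obtain a $\Q$-factorial model $Z'$ of bounded degree such that $(Z',\bDe_{Z'},\bN)$ is $\delta'$-lc and $\Lambda'=\bL_{Z'}\geq0$ has bounded degree. The bounds and $\delta'$ depend only on $d$ and $\eps$.

\step{Step 4. Return to the total space.}
Form \eqref{eq:relative} over this $Z'$, and put $h=\nu g$. By the negativity lemma, $V=g^*(\nu^*\Lambda'-\Lambda'')$ is effective. We have $K_W+s\bB_W+V+s\bM_W=h^*\Lambda'$. If $E\to P$, then
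$$
a(E;W,s\bB_W+V,s\bM)\geq m_E\bigl(\mu(P)-\ol{\Lambda'}(P)\bigr)=m_E\,a(P;Z',\bDe_{Z'},\bN)\geq\delta'.
$$
For all other $E$ the valuation is trivial on $\mathcal Z$, so $V$ does not contribute and the log discrepancy is at least $\eps$. Let $\eps''=\min(\eps,\delta')$, let $R$ be a general member of $s\bM$, and put $\Gamma=s\bB_W+V+R_W$. By Lemma \ref{lem:degree}, statement (B) applies to the $\eps''$-lc pair $(W,\Gamma)$ over $Z'$. It gives $H$ and $u$.

By convexity, $(W,(1+u/2)\Gamma)$ is $\eps''/2$-lc. If $(1-\eta)(1+u/2)\geq1$, then $(W,\Gamma/s)$ is $\eps''/2$-lc, and so is $(W,\bB_W,\bM)$. Finally,
$$
s(K_W+\bB_W+\bM_W)=h^*\Lambda'-V-(1-s)K_W.
$$
The degree of the right side is bounded above, by (B) and because $-K_W\cdot H^{d-1}\leq(d-1)H^d+2$, by adjunction on a curve section. As $s\geq1/2$, this ends the proof.
\end{proof}

\section{Reduction to linear systems}\label{sec:reduction}

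In this section $F$ is a difference field such that
\begin{equation}\tag{$\mathcal H$}\label{eq:H}
\sg_v\text{ has finite order for infinitely many closed points }v\in S.
\end{equation}
Then $\sg$ is an automorphism, since $[F:\sg F]=[F_v:\sg_vF_v]$ for almost all $v$. We call a subfield $L$ \emph{invariant} if $K\subset L$, $\sg L=L$, and $L$ is algebraically closed in $F$. In this case $\sg$ acts on the divisors, the b-divisors and the models of $F/L$. Our aim is:

\begin{prop}\label{prop:linear}
Assume \eqref{eq:H}, and that $F/K$ is uniruled. Then there are an invariant subfield $L\neq F$ and a column vector $w\in F^N$, with entries linearly independent over $L$, such that $F=L(w_i/w_j)_{i,j}$ and
$$
\sg w=gAw\qquad\text{for some }g\in F^*,\ A\in\GL_N(L).
$$
\end{prop}

\begin{lemma}\label{lem:periodic}
Assume \eqref{eq:H}. Let $L$ be invariant, and let $V\subset\mathbb P^m_L$ be a model of $F/L$ whose prime divisors are permuted by $\sg$. For every Weil divisor $D$ on $V$, the sequence $\deg\sg^iD$ is periodic.
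\end{lemma}

\begin{proof}
The automorphism $\sg$ comes from a semilinear isomorphism between two open subsets of $V$ whose complements have codimension at least two. For almost all $v$, the variety $V$ extends to a flat projective scheme over $\cO_{L,v}$, whose special fibre $V_v$ is normal with function field $F_v$. For almost all $v$, the isomorphism extends to open subschemes whose complements meet $V_v$ in codimension at least two. The specialization of divisors from $V$ to $V_v$ preserves degrees. It commutes with $\sg$, since it can be computed on these open subschemes. It suffices to take one such $v$ at which $\sg_v$ has finite order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Consider the invariant subfields $L\neq F$ such that $F/L$ is geometrically rationally connected. There is at least one, given by the maximal rationally connected fibration \cite[IV.5]{Kol}. We choose one for which $d=\operatorname{trdeg}(F/L)$ is minimal. We extend $\sg$ to $\ol F=F\otimes_L\ol L$.

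\step{Step 1. Almost invariant divisors.}
Let $H$ be very ample on a model $X$ of $F/K$, and put $\bH_i=\sg^i\ol H$. The first dynamical degree of a family of dominant rational maps over an integral noetherian scheme is lower semicontinuous for the Zariski topology \cite[\S1.3]{Xie}. By \eqref{eq:H} it equals $1$ on a dense subset of $S$, hence at the generic point. So the numbers $\bH_i\cdot\bH_0^{\dim X-1}$ grow subexponentially.

Write $\bD\preceq\bD'$ if $\bD'-\bD$ is $\Q$-linearly equivalent to an effective b-divisor. Siu's inequality \cite[Theorem 2.2.15]{Laz} gives $\bH_i\preceq c_i\bH_0$, with $c_i^{1/i}\to1$. From now on we restrict all b-divisors to the generic fibre $F/L$. The $\bH_i$ remain big and semiample, and the inequalities persist.

Let $\rho>1$ be a rational number, to be fixed in Step 4 in terms of $d$ only. Choose $n$ with $\sum_{i>n}\rho^{-i}c_i\leq\rho-1$, and set
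$$
\bM_k=\theta\sum_{i=0}^{n+k}\rho^{k-i}\bH_i\qquad(k\geq0).
$$
We choose the rational number $\theta>0$ so that, on a smooth model on which $\bM_0$ descends, $\bK+\bM_0$ is not pseudo-effective and $\bK+\rho\bM_0$ is big. This is possible because $\bK$ is not pseudo-effective. Then $\bK+\bM_k$ is big for $k\geq1$, and
\begin{equation}\label{eq:Mk}
\bM_{k+1}-\bM_k\text{ and }\bM_{k+1}-\sg\bM_k\text{ are semiample},\qquad\bM_k\preceq\rho^{k+1}\bM_0.
\end{equation}

\step{Step 2. A Mori fibre space.}
By (A), the $(\bK+\bM_0)$-program over $\ol L$ ends with a Mori fibre space $X_0\to Z$. Its general fibre $\Phi$ is a Fano variety with canonical singularities. Such varieties are bounded \cite{Bir0}, so $-mK_\Phi$ is very ample of bounded degree, for some $m$ depending only on $d$.

Let $\alpha_0(\bD)$ be the degree of $\bD_{X_0}$ on a general complete intersection curve of $|-mK_\Phi|$. This curve moves in a covering family and lies in the smooth locus of $X_0$. Hence $\alpha_0$ is nonnegative on effective b-divisors and takes integer values on integral ones. Moreover
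\begin{equation}\label{eq:alpha0}
\alpha_0(\bM_0)\leq-\alpha_0(\bK)\leq c,\qquad c=c(d).
\end{equation}

Let $\varpi=dh_1\wedge\dots\wedge dh_j\neq0$, with $h_i\in\ol F$. We claim that
\begin{equation}\label{eq:forms}
\alpha_0(\dv\varpi)\leq0,\qquad\text{and}\qquad\alpha_0(\dv\varpi)\leq-1\text{ unless all the }h_i\text{ lie in }\ol L(Z).
\end{equation}
Outside a subset of codimension two in $\Phi$, the bundle $\Omega^j_{X_0}|_\Phi$ is filtered by direct sums of copies of the $\Omega_\Phi^i$. So $\mathcal L=\cO(\dv\varpi)|_\Phi$ has a nonzero map to some reflexive sheaf $\Omega_\Phi^{[i]}$. If all the $h_i$ lie in $\ol L(Z)$, we can take $i=0$, and $\mathcal L$ has nonpositive degree. Otherwise we can take $i\geq1$, since $\ol L(Z)$ is algebraically closed in $\ol F$. As $X_0\to Z$ has relative Picard number one, $\mathcal L$ is ample, numerically trivial or anti-ample.
\begin{itemize}
\item If it is ample, Bogomolov--Sommese vanishing \cite[Theorem 7.2]{GKKP}, which says that its Iitaka dimension is at most $i$, forces $i=\dim\Phi$. Then $K_\Phi$ is big, which is absurd.
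\item If it is numerically trivial, it is torsion. The associated index one cover is a klt Fano variety with a nonzero reflexive $i$-form. This is impossible, as such a variety is rationally connected \cite[Theorem 5.1]{GKKP}.
\end{itemize}
So $\mathcal L$ is anti-ample, and \eqref{eq:forms} follows.

\step{Step 3. A test class.}
Let $L_0=F\cap\ol L(Z)$ and $L_{j+1}=L_0\cap\sg^{-1}L_j$. These fields decrease, are algebraically closed in $F$, and differ from $F$. So $L_{d+1}=L_d$. This gives $\sg L_d\subset L_d$, and comparing transcendence degrees we see that $L_d$ is invariant.

The maximal rationally connected fibration of $F/L_d$ contracts the general fibres of $\ol F/\sg^{-j}\ol L(Z)$ for $0\leq j\leq d$, since they are rationally connected. Its function field is therefore contained in $L_d$. Thus $F/L_d$ is rationally connected, and $L_d=L$ by the choice of $L$.

By Galois descent, the conjugates of $\ol L(Z)$ under $\operatorname{Gal}(\ol L/L)$ have intersection $L_0\otimes_L\ol L$. So the fields $(\gamma\sg^j)^{-1}\ol L(Z)$, for $\gamma\in\operatorname{Gal}(\ol L/L)$ and $0\leq j\leq d$, have intersection $\ol L$. They are algebraically closed in $\ol F$, so some $d$ of them, given by $(\gamma_\nu,j_\nu)$, already have this intersection. Put
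$$
\alpha(\bD)=\sum_{\nu=1}^d\alpha_0(\gamma_\nu\sg^{j_\nu}\bD).
$$
On any sufficiently high smooth model $Y$, the number $\alpha(\bD)$ depends only on $\bD_Y$. By \eqref{eq:forms}, $\alpha$ is a test class on $Y$. The class of $\bK$ is fixed by $\gamma\sg^j$, and the $\sg^j\bM_k$ are defined over $L$. Hence \eqref{eq:Mk} and \eqref{eq:alpha0} give
\begin{equation}\label{eq:small}
\alpha(\bK+\bM_k)\leq dc\,(\rho^{k+d+1}-1).
\end{equation}

\step{Step 4. A model whose divisors are permuted.}
For $k\geq1$, let $V_k$ be the $\operatorname{Proj}$ of the section ring of $(\bK+\bM_k)_Y$, where $Y$ is any smooth model on which $\bM_k$ descends. By \cite{BCHM} it is a model of $F/L$, on which the trace of $\bK+\bM_k$ is ample. A divisor $E\subset Y$ lies on $V_k$ if and only if some multiple of $(\bK+\bM_k)_Y$ is free at the generic point of $E$ and defines an isomorphism onto its image near this point. This property is preserved when we add a semiample divisor. By \eqref{eq:Mk},
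\begin{equation}\label{eq:nested}
\text{every divisor of }V_k\text{ or of }\sg V_k\text{ lies on }V_{k+1}.
\end{equation}

Let $\eta,\eps',r$ be given by Proposition \ref{prop:bounded} for $d$ and $\eps=1/2$. We claim that there is $b=b(d)$ such that $\Cl(V_k)$ has rank at most $b$ whenever $\alpha(\bK+\bM_k)<\eta$.

Indeed, the proposition with $B=0$ gives a model $W$ over $\ol L$ of bounded degree, such that $(W,0,\bM_k)$ is $\eps'$-lc and the big divisor $(\bK+\bM_k)_W$ has bounded degree. Let $R$ be a general member of $\bM_k$. Let $W'\to W$ be a $\Q$-factorial crepant model that extracts the exceptional divisors of log discrepancy at most $1$ for $(W,R_W)$ \cite[Corollary 1.4.3]{BCHM}. By Lemma \ref{lem:degree} and (B), the variety $W'$ lies in a bounded family. It is rationally connected, so the rank of $\Cl(W')$ is at most the second Betti number of a resolution, which can be bounded uniformly. If $E$ does not lie on $W'$, then $a(E;W,0,\bM_k)>1$. All sections of all multiples of $\bK+\bM_k$ then vanish along $E$, so $E$ does not lie on $V_{k,\ol L}$. Therefore $\Cl(W')$ surjects onto $\Cl(V_{k,\ol L})$, which contains $\Cl(V_k)$. This proves the claim.

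We now fix $\rho$ so that $dc(\rho^{b+d+2}-1)<\eta$. By \eqref{eq:small}, the groups $\Cl(V_1),\dots,\Cl(V_{b+1})$ have ranks between $1$ and $b$. If every divisor of a model $V$ lies on a model $V'$, the difference between the ranks of their class groups is the number of additional divisors on $V'$. By \eqref{eq:nested}, the ranks do not decrease with $k$, so $V_k$ and $V_{k+1}$ have the same rank for some $k$. The model $\sg V_k$ has this rank too. Hence $V_k$, $V_{k+1}$ and $\sg V_k$ have the same divisors. In other words, $\sg$ permutes the prime divisors of $V=V_k$.

\step{Step 5. The linear system.}
Let $D$ be a hyperplane section of $V$. By Lemma \ref{lem:periodic}, the effective divisors $\sg^iD$ have bounded degree. So they fall into finitely many algebraic equivalence classes over $\ol L$. The group $\Cl(V_{\ol L})$ is finitely generated, so its divisible subgroup of algebraically trivial classes is zero. Therefore $\sg^mD\sim D$ for some $m\geq1$.

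The divisor $D'=\sum_{0\leq i<m}\sg^iD$ satisfies $\sg D'\sim D'$. Hence the $L$-subspace $H^0(V,D')$ of $F$ is mapped by $\sg$ onto $gH^0(V,D')$, for some $g\in F^*$. It contains $H^0(V,D)$, so the ratios of its elements generate $F$ over $L$. We take for $w$ a basis of this subspace.
\end{proof}

\section{Main result}\label{sec:main}

\begin{thm}\label{thm:main}
In each of the cases {\rm(I)}, {\rm(II)} and {\rm(III)}, a difference field has zero curvature if and only if it is split.
\end{thm}

We first deal with translations of abelian varieties.

\begin{lemma}\label{lem:support}
Let $J$ be an abelian variety over $K$, and let $a\in J(K)$. If $\kappa_va$ reduces to $0$ at almost all $v\in\cC$, then $a=\varphi(q)$ for a homomorphism $\varphi:G\to J$ defined over $\ol K$.
\end{lemma}

\begin{proof}
\emph{Case} (I). We use Perucca's theorem \cite{Per}. Let $P,Q$ be rational points on the product of an abelian variety and a torus over a number field. If the order of $Q$ divides that of $P$ modulo almost all primes, then some endomorphism maps $P$ to a nonzero multiple of $Q$. For $P=(0,q)$ and $Q=(a,1)$, this shows that $a$ is torsion. Its order is preserved by almost all reductions, so $a=0$ by Lemma \ref{lem:coprime}.

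\emph{Case} (II). It is again enough to show that $a$ is torsion. Spread $J$ and $a$ out over a finitely generated ring $\mathcal R$ with fraction field $K$, flat over $\Z[q^{\pm1}]$, from which the exceptional places have been removed. The ring $\mathcal R/(q^n-1)$ is flat over $\Z$. So $na$ vanishes at all its primes, since it vanishes at those of characteristic zero. If $a$ is not torsion, N\'eron's specialization theorem \cite[\S11.1]{Ser} gives a specialization of $\mathcal R$ to a number field under which $a$ keeps infinite order. Then $q$ keeps infinite order too, and the specialized points satisfy the hypothesis of case (I). This is a contradiction.

\emph{Case} (III). We use the coordinates $(b_1,b_2)$ of \S\ref{par:local}. Let $\beta(b_1,b_2)$ be the vector of real coordinates of a holomorphic logarithm of $a$ in a basis of periods of $J$. It is real analytic, and maps points of $\frac1n\Z^2$ to points of $\frac1n\Z^{2\dim J}$. Its second differences on this grid are $O(n^{-2})$, hence zero for large $n$. So $\beta$ is affine, and the same property of the grids shows that its coefficients are integers. Thus, for a suitable logarithm,
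$$
\log a=b_1\Omega_1+b_2\Omega_2,
$$
where $\Omega_1,\Omega_2$ are periods of $J$. Apply $\bar\partial$ to this identity and to $p=b_1+b_2\omega$. Since $\bar\partial b_2\neq0$, we get $\Omega_2=\omega\Omega_1$. So $z\mapsto z\Omega_1$ defines a homomorphism $G_t\to J_t$ that maps $q$ to $a$. We conclude by choosing a point $t$ that defines an embedding $K\hookrightarrow\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The field $F(t)^\psi$ contains $F(t)^\sg$ and $K(t)$. So a split field has zero curvature. Conversely, suppose that $F$ has zero curvature. Then \eqref{eq:H} holds. We argue by induction on $\operatorname{trdeg}(F/K)$, the case $F=K$ being trivial.

\step{Case 1: $F/K$ is not uniruled.}
We replace $K$ by a finite extension when needed. There is a projective model on which all birational self-maps are isomorphisms in codimension one \cite[\S4]{PS}. By Lemma \ref{lem:periodic}, with $L=K$, the iterates of $f$ have bounded degree. By Weil's regularization theorem \cite{Wei,Yan}, $f$ belongs to an algebraic group that acts faithfully on a variety $X$ with function field $F$.

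Let $J$ be the Zariski closure of the subgroup generated by $f$. Its identity component is an abelian variety, since otherwise $X$ would be covered by rational curves. The action remains faithful modulo almost all $v$. So $f^{\kappa_v}$ reduces to the identity of $J$ at almost all $v\in\cC$. By Lemma \ref{lem:coprime}, $J$ is connected. By Lemma \ref{lem:support}, $f=\varphi(q)$ for a homomorphism $\varphi:G\to J$. The automorphism $(\xi,t)\mapsto(\varphi(t)^{-1}\xi,t)$ of $X\times G$ conjugates $(f(\xi),qt)$ to $(\xi,qt)$. Hence $F$ is split.

\step{Case 2: $F/K$ is uniruled.}
Let $L,w,g,A$ be as in Proposition \ref{prop:linear}. The field $L$ has zero curvature, so by induction $L(t)=C(t)$, where $C=L(t)^\sg$.

We claim that $A_{\kappa_v}$ is a scalar matrix modulo $\phi_v$, for almost all $v\in\cC$. For almost all $v$, the functions $g$ and $w_i$ are units, $A\in\GL_N(\cO_{L,v})$, the field $L_v$ is algebraically closed in $F_v$, and the reductions of the $w_i$ are linearly independent over $L_v$. The congruence $\sg^{\kappa_v}w\equiv w$ shows that
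$$
A_{\kappa_v}w\equiv\lambda w\bmod\phi_v\qquad\text{for some }\lambda\in\cO_{F,v}.
$$
Let $\pi_v$ be a uniformizer. Suppose that $A_{\kappa_v}=c+\pi_v^jA'$, where the scalar $c$ and the matrix $A'$ are defined over $\cO_{L,v}$, and $0\leq j<v(\phi_v)$. Then the reduction of $w$ is an eigenvector of the reduction of $A'$. The eigenvalue is algebraic over $L_v$, so it lies in $L_v$. By linear independence, the reduction of $A'$ is scalar. The claim follows by induction on $j$.

Consequently the linear system $\sg T=ATA^{-1}$, of rank $N^2$ over $C(t)$, has zero curvature. By Theorem \ref{thm:DVH} or Theorem \ref{thm:elliptic}, the space $M_N(C(t))$ has a basis $T_1,\dots,T_{N^2}$ of solutions. Consider
$$
U=\Bigl\{(c_i)\in F(t)^{N^2}:\ \sum c_iT_iw=0\Bigr\}.
$$
We have $\sg(\sum c_iT_iw)=gA\sum\sg(c_i)T_iw$, so $\sg U=U$. The reduced echelon basis of $U$ therefore has entries in $F(t)^\sg$. The line spanned by $w$ is the common kernel of the matrices $\sum c_iT_i$, for $(c_i)$ in this basis. So all the ratios $w_i/w_j$ lie in $F(t)^\sg(t)$. This field also contains $C(t)=L(t)$, and thus it equals $F(t)$.
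\end{proof}

Theorems \ref{thmintro:q} and \ref{thmintro:ell} are contained in the next statement. For Theorem \ref{thmintro:q}, one takes for $K$ the algebraic closure of $\Q(q)$ in $C$.

\begin{cor}\label{cor:general}
Let $C$ be a difference field on which $\sg$ is the identity, and let $C(x)$ be the function field of $G_C$. A system \eqref{eq:S} over $C(x)$ has a rational general solution if and only if almost all its curvatures are the identity.
\end{cor}

\begin{proof}
Let $F=C(x,y)$, with $\sg x=qx$ and $\sg y=R(x,y)$. A rational general solution is the same as a family $c_1,\dots,c_n\in F^\sg$ with $F=C(x,c)$. If it exists, then $F=F^\psi$.

Conversely, if $F$ has zero curvature, then $F=F^\sg(x)$ by Theorem \ref{thm:main} and \eqref{eq:split}. Write $F^\sg=C(Z)$. We get a birational map $G\times\mathbb A^n\dashrightarrow G\times Z$ over $G_C$. Its restriction to the fibre $x=q^m$ is birational for large $m$. So $Z$ is rational over $C$, and $F^\sg=C(c_1,\dots,c_n)$.
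\end{proof}

\section{Galois pseudogroup}\label{sec:galois}

We now drop all assumptions on the curvatures. In particular, $\sg$ need not be invertible.

\begin{thm}\label{thm:katz}
Let $F$ be a difference field with a point $x\in G(F)$ such that $\sg x=qx$. Then $F^\psi=F^\sg(x)$.
\end{thm}

\begin{proof}
The difference field $F^\psi$ has zero curvature, and it contains $F^\sg$ and $K(x)$. Apply Theorem \ref{thm:main} and \eqref{eq:split} to it.
\end{proof}

Let $C$ be as in Corollary \ref{cor:general}. Let $X$ be a smooth geometrically integral variety of dimension $m$ over $C$, with a dominant map $x:X\to G_C$. Let $f$ be a dominant rational self-map of $X$ with $x\circ f=qx$. We write $F_k$ for the function field of the frame bundle of order $k$, that is, of the variety of $k$-jets of invertible formal maps $(\mathbb A^m,0)\to X$. Local transformations of $X$ act on frames by composition, and so $f$ makes $F_k$ a difference field.

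By a \emph{pseudogroup} we mean one defined by rational differential invariants. It is given by subfields $I_k\subset F_k$ for $k\geq0$, and consists of the local transformations that fix all their elements. The \emph{Galois pseudogroup} of $f$ is the one defined by the fields $F_k^\sg$ (see \cite{CR}, and \cite{Gra} for $q$-difference systems). Its \emph{transversal part} consists of the transformations that also fix $x$.

By analogy with the linear case, we say that the pseudogroup defined by $(I_k)$ \emph{contains almost all the curvatures} if, for each $k$ and each $h\in I_k$, almost all the curvatures fix the reduction of $h$ modulo $\phi_v$.

\begin{cor}\label{cor:malgrange}
The transversal Galois pseudogroup of $f$ is the smallest pseudogroup that contains almost all the curvatures.
\end{cor}

\begin{proof}
The condition on $(I_k)$ says that $I_k\subset F_k^\psi$ for all $k$. So the smallest such pseudogroup is defined by the fields $F_k^\psi$. By Theorem \ref{thm:katz} these are the fields $F_k^\sg(x)$, which define the transversal Galois pseudogroup.
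\end{proof}

This proves Theorem \ref{thmintro:katz}. For linear $q$-difference systems, the description of the Malgrange--Granier groupoid by curvatures is due to Di Vizio and Hardouin \cite{DVH2}.

\end{document}
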